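\documentclass[10pt,a4paper,oneside,reqno]{amsart}
\usepackage[totalwidth=14.5cm,totalheight=22.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{principal}{Theorem}
\renewcommand{\theprincipal}{\Alph{principal}}
\newtheorem{corx}[principal]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\psl}{\mathrm{PSL}(2,\mathbb{R})}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}

\begin{document}

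\title[Geometrization and domination]{Geometrization and domination for representations of non-zero Euler number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a representation of a closed surface group into $\psl$ with non-zero Euler number is the holonomy of a branched hyperbolic metric, unless it is obtained from a Fuchsian representation of smaller genus by collapsing handles. This settles a conjecture of Goldman in its strong form. We use it to remove the branched immersion hypothesis from the domination theorem of Diaf, Mesbah and Sagman, and to determine the Euler numbers of the branched hyperbolic surfaces that dominate a given representation of non-zero Euler number. Every such pair yields a branched anti-de Sitter $3$-manifold.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\Sigma$ be a closed oriented surface of genus $g\geq2$ with fundamental group $\Gamma$, and let $G=\psl$ act on the hyperbolic plane $(\HH,\sigma)$. A representation $\rho:\Gamma\to G$ has an Euler number $\eu(\rho)\in[2-2g,2g-2]$, whose extreme values characterize the Fuchsian representations \cite{Gol88}. Following Diaf, Mesbah and Sagman \cite{DMS}, we say that $j$ dominates $\rho$ \emph{in the pullback sense} if there are a $\rho$-equivariant $C^1$ map $f$ and a $j$-equivariant $C^1$ map $h$ from $\widetilde\Sigma$ to $\HH$ with $f^*\sigma<h^*\sigma$. This means that $f^*\sigma\leq h^*\sigma$, with strict inequality wherever $h^*\sigma$ is non-degenerate. The domination is \emph{in the harmonic maps sense} if $f$ and $h$ can be taken harmonic for the same complex structure on $\Sigma$.

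Every non-Fuchsian representation is dominated by a Fuchsian one \cite{DT16,GKW}, and such pairs describe closed anti-de Sitter $3$-manifolds. The paper \cite{DMS} asks when $j$ can be chosen non-Fuchsian. Its Theorem A produces a dominating $j$ of each Euler number larger than $\eu(\rho)>0$, under the hypothesis that the $\rho$-equivariant harmonic map is a branched immersion. We call $\rho$ \emph{geometric} if it admits an equivariant branched immersion, that is, if it is the holonomy of a branched hyperbolic metric. Such a map is holomorphic or antiholomorphic for the complex structure that it induces. Hence the hypothesis of \cite{DMS} holds for some complex structure exactly when $\rho$ is geometric.

Tan \cite{Tan} observed that some representations of non-zero Euler number are not geometric. His examples are of the following kind.

\begin{defi}
A representation is a \emph{pinch} if it is the composition of a Fuchsian representation of a closed surface $\Sigma_0$ with the homomorphism induced by a map $\Sigma\to\Sigma_0$ that collapses a one-holed subsurface of positive genus to a point.
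\end{defi}

A pinch is not geometric, since a developing map would descend to a branched covering $\Sigma\to\Sigma_0$ of degree $\pm1$.

\subsection{Main results}
Our first theorem says that there is no other obstruction.

\begin{principal}\label{thmA}
A representation $\rho:\Gamma\to\psl$ with $\eu(\rho)\neq0$ is the holonomy of a branched hyperbolic metric on $\Sigma$ if and only if it is not a pinch. In particular, it is such a holonomy whenever it is faithful or has dense image.
\end{principal}

The statement for dense image is a conjecture of Goldman \cite[Conjecture 3.9]{Gol06}, and the statement for faithful representations is the conjecture recalled in \cite[Section 1.1]{DMS}. A pinch is unfaithful, has discrete image, and has the same volume as the quotient of $\HH$ by its image. So Theorem \ref{thmA} also proves the strong form of Goldman's conjecture formulated by Deroin and Tholozan \cite[Conjecture 1]{DT26}.

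We deduce a domination theorem with no hypothesis on harmonic maps and with the optimal range of Euler numbers.

\begin{principal}\label{thmB}
Let $\rho:\Gamma\to\psl$ have non-zero Euler number and let $k\in\Z$. The following are equivalent.
\begin{enumerate}
\item $|\eu(\rho)|<|k|\leq2g-2$.
\item There are a representation $j$ with $\eu(j)=k$, a $j$-equivariant branched immersion $h$ and a smooth $\rho$-equivariant map $f$ such that $f^*\sigma<h^*\sigma$.
\end{enumerate}
If $\rho$ is not a pinch, there is a complex structure on $\Sigma$ for which, for every $k$ as in (1), both $f$ and $h$ can be taken to be harmonic branched immersions.
\end{principal}

Theorem B of \cite{DMS} associates with the data in (2) a branched anti-de Sitter $3$-manifold. It is fibered by timelike circles over the complement of the branch points of $h$, and its holonomy factors through $(j,\rho):\Gamma\to G\times G$. We therefore obtain the following.

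\begin{corx}\label{corC}
For every $\rho$ and $k$ with $0<|\eu(\rho)|<|k|\leq 2g-2$, there is a branched anti-de Sitter $3$-manifold with holonomy $(j,\rho)$, where $\eu(j)=k$.
\end{corx}

\subsection{Branched hyperbolic structures}
Several cases of Theorem \ref{thmA} were known. After work of Mathews \cite{Mat} and Faraco \cite{Far21}, Deroin and Tholozan \cite{DT26} proved it for $|\eu(\rho)|=2g-3$. Lin \cite{Lin} proved it when every simple closed curve has hyperbolic holonomy, and deduced, with the help of \cite{MW}, that it holds for almost every representation. Faraco \cite{Far26} characterized the discrete geometric representations. Our proof does not rely on these results.

Call $\rho$ \emph{tame} if it sends no simple closed curve to an elliptic element of infinite order. If $\rho$ is not tame, we show that the closure of its mapping class group orbit has interior points, and we conclude with the ergodicity theorem of March\'e and Wolff \cite{MW}. This use of twist flows follows \cite{PX,GX,MW}.

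If $\rho$ is tame, we minimize the energy of equivariant maps over Teichm\"uller space. The study of the nodal limit, and the gluing of its non-constant components along curves of constant curvature, are taken from \cite{DT26} and \cite{Lin}; the cancellation of oppositely oriented collars appears in \cite{Lin}. The difficulty lies in the subsurfaces that collapse in the limit, and here our argument is different. For a tame representation, only finitely many numbers in $(-2,2)$ are traces of simple closed curves. A Dehn twist along a curve with nearly trivial holonomy changes traces in small steps, so it tends to violate this finiteness. We use this to show that the collapsing subsurfaces can be taken to have elementary holonomy. They can then be filled in explicitly.

\subsection{Future directions}
We do not treat domination for representations of Euler number zero. For pinches, we obtain domination by non-Fuchsian representations only in the pullback sense. We also do not decide whether a representation with dense image can be tame, which is closely related to Bowditch's question \cite{MW}.

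\subsection{Outline of the paper}
Section \ref{sec2} collects preliminaries and surgeries. Section \ref{sec3} treats representations that are not tame. Sections \ref{sec4} and \ref{sec5} analyze the degenerations of a tame representation. We prove Theorem \ref{thmA} in Section \ref{sec6} and Theorem \ref{thmB} in Section \ref{sec7}.

\section{Preliminaries}\label{sec2}
\subsection{Curves, volume and area}
A \emph{curve} is a simple closed curve. Boundary curves are oriented so that the surface lies on their left. We often write $c$ for $\rho(c)$, and we call a curve elliptic, parabolic or hyperbolic according to its holonomy. It is \emph{killed} if its holonomy is trivial. Two disjoint curves $a$ and $b$ joined by an embedded arc have a band sum, which is a curve with holonomy $ab$ once both are based and oriented by means of the arc. If the arc crosses once a curve $m$ disjoint from $a$ and $b$, Dehn twists along $m$ produce the curves $a\,m^kb\,m^{-k}$.

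A representation is \emph{reducible} if it fixes a point of $\partial\HH$. It is \emph{elementary} if it is reducible, fixes a point of $\HH$ or preserves a geodesic. By Selberg's lemma, the torsion elements in the image of a representation have bounded order.

For a compact surface $V$ with $\chi(V)<0$, let $\Vol(\rho|_V)$ be $2\pi$ times the Toledo invariant. We use the following properties \cite{BIW,KM}.
\begin{enumerate}[label=(V\arabic*)]
\item It is continuous in $\rho$, additive when $V$ is cut along curves, and zero for elementary representations.
\item It is the signed area of any equivariant map of finite energy on a punctured Riemann surface diffeomorphic to the interior of $V$. For closed $V$ it equals $2\pi\eu(\rho)$.
\item If no boundary curve is elliptic, it lies in $2\pi\Z$.
\item It is at most $2\pi|\chi(V)|$ in absolute value. It equals $2\pi|\chi(V)|$ exactly for the holonomies of complete hyperbolic structures on the interior of $V$ that induce its orientation.
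\end{enumerate}

Let $\A(\rho)$ be the infimum of the unsigned areas of the equivariant Lipschitz maps. It is also the infimum of the energy over all complex structures and equivariant maps. Indeed, energy dominates area, and the energy of a smooth map $f$ for the metric $f^*\sigma+\varepsilon\sigma_0$, with $\sigma_0$ a fixed metric, tends to its area as $\varepsilon\to0$. Elementary representations have $\A=0$: in the reducible case, the map $x+iy\mapsto x+iTy$ commutes with the stabilizer of $\infty$ and divides areas by $T$.

A geometric representation is \emph{positive} or \emph{negative} according to the orientation of its developing map. That map is onto, by completeness. The geometric representations form a mapping class group invariant set, which is open by the Ehresmann--Thurston principle (see \cite{Tan,DT26}). We will also use the existence of a conformal hyperbolic metric with prescribed cone angles whenever the Gauss--Bonnet area is positive \cite{McO,Tro}.

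\subsection{Surgeries}
Suppose that two positive branched immersions are defined on the two sides of a curve, and send it to the same invariant line or circle from opposite sides. They can then be glued, after a reparametrization in a collar. The next two lemmas provide pieces to be glued in this way.

\begin{lemma}\label{lem:rot}
Let $W$ be a planar surface whose holonomy consists of rotations about $o\in\HH$, and let $\alpha_i>0$ be such that its $i$-th boundary curve rotates by $2\pi\alpha_i$. For every $r>0$ there is a positive equivariant branched immersion of $W$ into the disc of radius $r$ about $o$ that sends the $i$-th boundary curve to the boundary circle, with total angle $2\pi\alpha_i$.
\end{lemma}
\begin{proof}
The sum $N=\sum\alpha_i$ is a positive integer. Take the multivalued function $\Phi=(z-z_0)^N\prod_{i\geq1}(z-z_i)^{-\alpha_i}$ on the sphere, restrict it to $\{|\Phi|\leq R\}$ with $R$ large, and rescale.
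\end{proof}

A hyperbolic or parabolic one-parameter group acts by horizontal translations in suitable oriented coordinates $(x,y)\in\R^2$ on $\HH$. We call $y$ the height.

\begin{lemma}\label{lem:trans}
Let $W$ be a planar surface with holonomy in such a group, whose boundary curves translate by $t_i\neq0$. Let $y_i$ be heights with $y_i<y_j$ whenever $t_i>0>t_j$. There is a positive equivariant branched immersion of $W$ that sends the $i$-th boundary curve to the line $y=y_i$.
\end{lemma}
\begin{proof}
Integrate a meromorphic $1$-form on the sphere with simple poles and boundary periods $t_i$. Its ends are half-infinite cylinders, going down if $t_i>0$ and up if $t_i<0$. Increasing reparametrizations of $y$ commute with the group, so we may put all the critical values at heights between the two families of $y_i$. Then truncate.
\end{proof}

\begin{lemma}\label{lem:cancel}
Let $D_+$ and $D_-$ be disjoint discs in $\Sigma$ joined by an arc. Suppose that, on a lift of this configuration, an equivariant map $f$ is constant on the arc and maps $D_+$ and $D_-$ onto the same disc $D$, injectively on the interiors and with opposite orientations. Then $\A(\rho)\leq\operatorname{Area}(f)-2\operatorname{Area}(D)$.
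\end{lemma}
\begin{proof}
Thicken the arc to a band on which $f$ is constant. The union with $D_\pm$ is a disc whose boundary traces a loop and then its inverse. Refill it with zero area.
\end{proof}

\subsection{Connected sums}
Representations $\rho_1$ and $\rho_2$ of two closed surfaces define a representation $\rho_1\#\rho_2$ of the connected sum, through the free product. The tube can be attached at any two points of the universal covers, and all choices differ by mapping classes. In particular, up to mapping classes, the operation is commutative and associative, and is unchanged if $\rho_i$ is conjugated by an element of its image. Tubes can be mapped with zero area, so $\A$ is subadditive. We write $(1,t)$ for the representation of a torus that sends a basis to $1$ and $t$.

\begin{lemma}\label{lem:sum}
Let $\rho_1$ be positive.
\begin{enumerate}
\item If $\rho_2$ is positive, then $\rho_1\#\rho_2$ is positive and not Fuchsian.
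\item If $\rho_2$ is negative, then $\A(\rho_1\#\rho_2)<|\Vol(\rho_1)|+|\Vol(\rho_2)|$.
\item For $t\in G$, the sum $\rho_1\#(1,t)$ is positive, unless $\rho_1$ is Fuchsian and $t$ lies in its image. In that case it differs from $\rho_1\#(1,1)$ by a mapping class.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f_i$ be the developing maps. For (1) and (2), attach the tube at regular points with the same image, and apply Lemma \ref{lem:rot} with $\alpha_1=\alpha_2=1$, or Lemma \ref{lem:cancel}.

For (3), the same gluing works if there are points $p,q$ in different orbits with $f_1(q)=tf_1(p)$. If $f_1$ has a branch point, take distinct points $q,q'$ near it with the same image, and take $p$ with $tf_1(p)=f_1(q)$. One of $q,q'$ is not in the orbit of $p$. If $\rho_1$ is Fuchsian and $t$ is not in its image, a generic $p$ works. Finally, sliding one foot of the handle around a loop $\gamma$ multiplies $t$ by $\rho_1(\gamma)$.
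\end{proof}

\section{Elliptic curves of infinite order}\label{sec3}
We call a curve \emph{irrational} if it is elliptic of infinite order. The goal of this section is the following.

\begin{prop}\label{prop:wild}
If $\eu(\rho)\neq0$ and $\rho$ is not tame, then $\rho$ is geometric.
\end{prop}

We may assume $e=\eu(\rho)>0$. Let $\mathcal M$ be the symplectic manifold of conjugacy classes of representations of Euler number $e$, and let $Z\subset\mathcal M$ be the closure of the mapping class group orbit of $\rho$. The twist flow along an elliptic curve is an analytic circle action,and on each of its circles the Dehn twist acts by the rotation angle of the curve. The flow is generated by a non-zero multiple of the Hamiltonian vector field of the trace of the curve \cite{Gol86}. So if a curve is irrational at a point of $Z$, the circle through that point lies in $Z$.

In this section we write elements of $G$ as matrices $\left(\begin{smallmatrix}\alpha&\beta\\ \bar\beta&\bar\alpha\end{smallmatrix}\right)$ with $|\alpha|^2-|\beta|^2=1$.

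\begin{lemma}\label{lem:open}
If a non-separating curve $a$ is irrational for some point of $Z$, then $Z$ contains an open set of representations for which $a$ is elliptic.
\end{lemma}
\begin{proof}
We first show that, at this point, the differentials of the traces of irrational curves span the cotangent space. Consider a first-order deformation that preserves all these traces. After conjugation, it preserves $a=\operatorname{diag}(e^{i\theta},e^{-i\theta})$.

Let $b$ cross $a$ once. The curves $a^kb$ have traces $2\re(e^{ik\theta}\alpha(b))$, which take infinitely many values in $(-2,2)$. So infinitely many of these curves are irrational, and $\alpha(b)$ is preserved. Thus the trace of any curve that crosses an irrational curve once is preserved. If $d$ is non-separating and disjoint from $a$, choose $b$ crossing each of $a$ and $d$ once. Then $d$ crosses once an irrational curve $a^kb$, so its trace is preserved too.

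Cut $\Sigma$ along $a$ and choose $2g-1$ disjoint arcs from one side of $a$ to the other whose complement is a disc. They give loops $b_i$ that generate $\Gamma$ together with $a$. Write $\alpha_i,\beta_i$ for their entries. For $i\neq j$, some $l$, and two consecutive values of $k$, the loops $a^kb_ja^lb_i^{-1}$ are non-separating curves disjoint from $a$. Their traces determine the upper left entry
$$e^{il\theta}\alpha_j\bar\alpha_i-e^{-il\theta}\beta_j\bar\beta_i$$
of $b_ja^lb_i^{-1}$. Hence all the $\beta_j\bar\beta_i$ are preserved, including those with $i=j$. Some $\beta_i$ is non-zero because the representation is not elementary. After conjugation by rotations it is preserved, and then so is every $\beta_j$. The deformation is therefore trivial.

Choose irrational curves whose trace differentials form a basis, with twist flows $\Phi^1,\dots,\Phi^{6g-6}$. Suppose that the image of our point under $\Phi^{k}_{s_k}\cdots\Phi^1_{s_1}$ lies in $Z$ for all small $(s_1,\dots,s_k)$. The trace of the next curve is an analytic function of these parameters. Whether or not it is constant, the curve is irrational for a dense set of them. Since $Z$ is closed, the statement for $k+1$ follows. For $k=6g-6$ we obtain a neighbourhood of the point.
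\end{proof}

\begin{lemma}\label{lem:sep}
If $g\geq3$ and a separating curve $c$ is irrational for $\rho$, then a non-separating curve is irrational for some point of $Z$.
\end{lemma}
\begin{proof}
Normalize $c=\operatorname{diag}(e^{i\theta},e^{-i\theta})$ and put the base point on $c$. If a non-separating curve disjoint from $c$ is killed, its band sum with $c$ is irrational and we are done. Assume that this does not happen.

We claim that a side of $c$ of genus at least $2$ contains based non-separating curves $d_k$ of constant trace with $|\alpha(d_k)|\to\infty$. Choose handles $(a_i,b_i)$ on this side with $[a_1,b_1]\neq1$. If $[a_1,b_1]$ is not elliptic, it fails to commute with one of $a_1,b_1$, and twisting that loop along the boundary of the handle gives an unbounded sequence of conjugates. If $[a_1,b_1]$ is elliptic, then $a_1$ and $b_1$ are hyperbolic, and one of them, say $a_1$, does not commute with $a_2$. We then twist along $a_1$ an arc that crosses $a_1$ once and continues to $a_2$. This proves the claim.

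The other side contains based non-separating curves $e_k$ with $|\alpha(e_k)|\to\infty$. This follows from the claim if its genus is at least $2$. If it is a handle $(a,b)$, then $a$ and $b$ are hyperbolic with crossing axes and we take $ab^k$.

Let $d_k'=d_k^{-1}c$, so that $\alpha(d_k')=e^{i\theta}\overline{\alpha(d_k)}$. For $d\in\{d_k,d_k'\}$, the band sum of $d$ and $e_k$ is non-separating. Along the twist circle of $c$, its trace is
$$2\re\big(\alpha(d)\alpha(e_k)\big)+2\re\big(e^{i\varphi}\beta(d)\overline{\beta(e_k)}\big).$$
If this function meets $(-2,2)$ for some large $k$, we are done. Otherwise $|\re(\alpha(d)\alpha(e_k))|\geq|\beta(d)\beta(e_k)|$, so $\alpha(d)\alpha(e_k)$ is asymptotically real for both choices of $d$. Then $\alpha(d_k')/\alpha(d_k)$ is asymptotically real. But $\alpha(d_k)$ has constant real part and is unbounded, so this ratio tends to $-e^{i\theta}$, which is not real.
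\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wild}]
Suppose that $g=2$ and that a separating curve is elliptic. Each side is then the holonomy of a hyperbolic torus with one cone point of angle less than $2\pi$ \cite[Section 3.4]{Gol03}. If their orientations were opposite, their angles would be equal and their volumes would cancel. So the orientations agree and Lemma \ref{lem:rot} applies.

In all other cases, Lemmas \ref{lem:open} and \ref{lem:sep} show that $Z$ contains an open subset of the set $\mathcal{NH}\subset\mathcal M$ of representations with a non-hyperbolic essential curve. Also $1\leq e\leq2g-3$. Use Lemma \ref{lem:rot} to glue a hyperbolic torus with a cone point of angle $\pi$ to a surface of genus $g-1$ with a cone point of angle $\pi$ and $2g-3-e$ simple branch points. The result has Euler number $e$ and an elliptic curve, so $\mathcal{NH}$ contains an open set of geometric representations. The mapping class group acts ergodically on $\mathcal{NH}$ \cite[Theorem 1.6]{MW}. Hence $Z$ meets the geometric locus, which is open and invariant.
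\end{proof}

\section{Degenerations of tame representations}\label{sec4}
The next three sections are mostly devoted to the following statement.

\begin{prop}\label{prop:tame}
A tame representation of a closed surface group is a connected sum of elementary representations and of geometric representations that all have the same sign.
\end{prop}

We argue by induction on the genus, and we may assume that $\rho$ is not elementary. Suppose that $\rho$ kills an essential separating curve. Then it is a connected sum of two tame representations, with Euler numbers $e_1$ and $e_2$. If $e_1e_2\geq0$, we are done by induction. If $e_1e_2<0$, induction and Lemma \ref{lem:sum}(2) bound $\A(\rho)$. We may therefore assume:
\begin{itemize}
\item[(K)] Every killed essential curve is separating, and satisfies $e_1e_2<0$ and $\A(\rho)<2\pi(|e_1|+|e_2|)$. In particular, no handle has abelian holonomy.
\end{itemize}
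Here we used that a killed non-separating curve lies in a handle with killed boundary. We will prove that $\rho$ is geometric.

From now on, curves, subsurfaces and conjugations depend on an index $n\to\infty$, which we usually omit, and we pass to subsequences freely. Tameness is used in the following form.
\begin{itemize}
\item[(T)] Only finitely many numbers in $(-2,2)$ are traces of curves.
\end{itemize}
So a curve whose trace tends to $\pm2$ is eventually non-elliptic, and a trace that converges in $(-2,2)$ is eventually constant. Moreover, the traces of a family of curves cannot cross a fixed subinterval of $(-2,2)$ in steps of size $o(1)$.

\subsection{Blocks}
A \emph{block} is a subsurface $Y\subset\Sigma$ of fixed topological type with the following data. After a choice of marking and a conjugation, called the \emph{frame} of $Y$, the restriction $\rho|_Y$ converges to a representation $\rho_Y$. The interior of $Y$ is a punctured Riemann surface, with a non-constant $\rho_Y$-equivariant map $f_Y$ that is holomorphic or antiholomorphic. The block is accordingly \emph{positive} or \emph{negative}.

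By the Schwarz lemma, no boundary curve is hyperbolic for $\rho_Y$. We call it a \emph{cone}, a \emph{cusp} or a \emph{hole} if its limit holonomy is elliptic, parabolic or trivial. By removal of singularities, $f_Y^*\sigma$ has a cone point at a cone and a standard cusp at a cusp, and $f_Y$ extends across a hole. After filling in the cones and holes, we obtain a complete cone surface of area $|\Vol(\rho_Y)|$, which we call the area of the block. Note that a cusp of a positive block is conjugate in $G$ to $z\mapsto z-1$.

\begin{lemma}\label{lem:ray}
The image $\Gamma_Y$ of $\rho_Y$ is dense or is a lattice. If $C\in\mathfrak{sl}(2,\R)$ is nilpotent and non-zero, then either $\inf_{\gamma\in\Gamma_Y}\|\Ad(\gamma)C\|=0$, or $C$ commutes with a $\Gamma_Y$-conjugate of a cusp.
\end{lemma}
\begin{proof}
Let $\xi$ be the fixed point of $C$. Choose a ray towards $\xi$ that starts in the image of $f_Y$ and avoids the countably many images of singular points. By completeness it lifts to the cone surface. If the lift returns to a compact set at arbitrarily large times, the infimum is zero. Otherwise it ends in a cusp. In both cases $\xi$ is a limit point of $\Gamma_Y$. A finitely generated group with full limit set is dense or is a lattice.
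\end{proof}

\subsection{Holes}
Let $c$ be a curve outside $Y$, joined to $\partial Y$ by an arc, that tends to $1$ in the frame of $Y$. Adding a pair of pants to $Y$ gives the same block with one more hole, so we call $c$ a hole of $Y$ in this case too. Write a hole as $c=\exp C_n$ with $C_n\to0$. Its \emph{size} is $\kappa=\|C_n\|$. Pushing the hole around a fixed loop $\gamma$ of $Y$ is a mapping class. It changes the holonomy of each fixed loop of $Y$ by $O(\kappa)$, and conjugates $c$ by an element that tends to $\rho_Y(\gamma)$.

\begin{lemma}\label{lem:hole}
Let $c$ be a hole of a positive block $Y$ that is not killed. Then no curve of $Y$ is elliptic for $\rho_Y$, and every limit $C$ of $C_n/\kappa$ is conjugate in $G$ to the generator of the translations $z\mapsto z+t$, $t>0$. For a negative block the sign of $t$ is reversed.
\end{lemma}
\begin{proof}
Suppose that $\rho_Y(b)$ is elliptic. By (T), the curves $b$ and $bc$ eventually have the same trace, so $\tr(\rho_Y(b)C)=0$. By pushing, the same holds with $\Ad(\gamma)C$ in place of $C$, for every $\gamma\in\Gamma_Y$. These vectors span $\mathfrak{sl}(2,\R)$, a contradiction.

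Fill in the hole and cut $Y$ into pairs of pants. By (V1)--(V4), on one of them $\rho_Y$ is the holonomy of a positively oriented hyperbolic structure. Let $a$ and $b$ be two of its boundary curves, and place the hole in it. Let $\xi^\pm$ be the attracting and repelling fixed points of $\rho_Y(a)$, which coincide if it is parabolic. Normalize $\xi^+=\infty$. This point lies on the left of $b$, so $B=\rho_Y(b)$ has a lift with $\tr B\geq2$ and $B_{21}>0$. Therefore
$$\tr\left(\begin{pmatrix}1&y\\0&1\end{pmatrix}B\right)=\tr B+yB_{21}$$
takes all values in $(-2,2)$ for $y<0$.

View $C$ as a vector field on $\partial\HH$, and suppose that it is negative somewhere. Let $m=ac$. The loops $m^kcm^{-k}b$ are curves, before and after any push. So we contradict (T) if we obtain $z\mapsto z+y$ as a limit of $m^{k_n}cm^{-k_n}$ for a dense set of $y<0$.

Suppose that $\rho_Y(a)$ is hyperbolic. Let $\lambda_n>1$ be the largest eigenvalue of $\Ad(\rho(a))$, and choose $k_n$ with $\lambda_n^{k_n}\kappa\to y_*>0$. After a push along $\gamma$, the corresponding eigenvalue for $m$ is $\lambda_n+O(\kappa)$, and $k_n\kappa\to0$. Hence $m^{k_n}cm^{-k_n}$ tends to the translation by $y_*\,\ell(\Ad(\gamma)C)$, where the linear form $\ell$ is evaluation at $\xi^-$, up to a positive factor. This form is the pairing with a nilpotent vector that fixes $\xi^-$. The $\Gamma_Y$-orbit of that vector is dense in its half-cone. This is clear if $\Gamma_Y$ is dense, and is Hedlund's theorem \cite{Hed} if it is a lattice, since $\xi^-$ is not a parabolic point. So the numbers $\ell(\Ad(\gamma)C)$ are dense in $(-\infty,0)$.

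Suppose that $\rho_Y(a)$ is parabolic. After a push, $C$ is negative at $\infty$. Write $m=\exp M$, with $M$ convergent and of translation length $l\to0$; by (T), $m$ is not elliptic. Then
$$\Ad(m^k)C_n=C_n+\frac{\sinh lk}{l}[M,C_n]+\frac{\cosh lk-1}{l^2}[M,[M,C_n]].$$
The vector $[M,[M,C_n]]/\kappa$ tends to a negative constant vector field. For large $k$ and $n$, the last coefficient dominates the others, and the ratio of its consecutive values is close to $1$. So every $y<0$ is obtained.

Thus $C$ is non-negative on $\partial\HH$. It is not elliptic, by (T), so it is a positive nilpotent element.
\end{proof}

\begin{remark}
The remaining sign cannot be excluded by this argument. Yang's representations of the four-punctured sphere \cite{Yang} have one puncture of that sign and no elliptic curve.
\end{remark}

\subsection{The limit of a minimizing sequence}
A pair of pants is \emph{small} if its holonomy lifts to $\mathrm{SL}(2,\R)$ with all three boundary traces tending to $2$. By (T), its boundary curves are not elliptic. Its volume is zero by (V3) and (V4), because the product of the boundary traces of a hyperbolic pair of pants is negative. A \emph{rotation piece} is a planar subsurface whose holonomy fixes a point of $\HH$ and whose boundary curves are cones of blocks.

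\begin{defi}
A \emph{degeneration} is a sequence of decompositions of $\Sigma$, along essential curves called \emph{cuffs}, into blocks, rotation pieces and small pairs of pants. We require that the total area of the blocks is at most $\A(\rho)$, and that each block either has no hole or has a hole as its only boundary curve.
\end{defi}

\begin{lemma}\label{lem:notkilled}
Suppose that $\Sigma$ is cut into blocks of total area at most $\A(\rho)$ and pieces of volume $o(1)$. Then no cuff is killed for large $n$.
\end{lemma}
\begin{proof}
A killed cuff would separate, and additivity would give $2\pi(|e_1|+|e_2|)\leq\A(\rho)+o(1)$. Since $e_1$ and $e_2$ take finitely many values, this contradicts (K).
\end{proof}

\begin{prop}\label{prop:exist}
There is a degeneration.
\end{prop}
\begin{proof}
We begin as in \cite{DT26}. Choose complex structures whose equivariant harmonic maps $f_n$, which exist by \cite{Don,Cor}, have energies tending to $\A(\rho)$. After changes of marking, the complex structures converge to a stable nodal curve, smoothly away from a multicurve. Let $V$ be a component of the complement. By the interior gradient estimate for harmonic maps to $\HH$, after post-composition by isometries, the $f_n$ converge on compact subsets of $\widetilde V$ to a harmonic map $f_V$, equivariant for a limit $\rho_V$ of $\rho|_V$. The energies of the $f_V$ add up to at most $\A(\rho)$.

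A variation of the complex structure supported in a compact subset of $V$ lowers the energy of $f_n$ by at most $o(1)$. So it does not lower the energy of $f_V$, and the Hopf differential of $f_V$ vanishes. Thus either $V$ is a block, or $f_V$ is constant and $\rho_V$ fixes a point of $\HH$.

If the trace of a cuff converges in $(-2,2)$, its fixed point stays bounded in the frames of both adjacent components. Let $Q$ be a maximal union of constant components glued along such cuffs. Then $\rho|_Q$ converges to a representation into a rotation group.

Suppose that some boundary curve of $Q$ is a cone of a block $Y$. An essential curve of $Q$, peripheral or not, with trivial limit holonomy would be a hole of $Y$. Lemmas \ref{lem:notkilled} and \ref{lem:hole} exclude this. So $Q$ is planar, and all its essential curves are elliptic in the limit. Cut it into pairs of pants. By (T), their boundary traces are eventually equal to the limit traces, so their holonomies are eventually abelian. Hence $Q$ is a rotation piece.

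Otherwise every boundary curve of $Q$ has trivial limit holonomy. By tameness and (T), the limit holonomy of each handle of $Q$ is finite cyclic, so the handle contains a non-separating curve with trivial limit. Cutting along these curves leaves a planar surface with trivial limit holonomy, which we cut into small pairs of pants.

Finally, suppose that a block has a hole and another boundary curve. That curve is not a cone, by Lemma \ref{lem:hole}. We cut off a pair of pants containing both. It is small, and what remains is the same block with the hole filled in. We repeat this as long as possible.
\end{proof}

We will need to move holes an unbounded number of times. The \emph{error} of a decomposition is the largest of the distances between $\rho|_Y$ and $\rho_Y$ on fixed generating sets, and of the numbers $|\tr c-2|$ for the cuffs of small pairs of pants. Suppose that a hole is allowed some set of positions, and let $\delta_n\to0$ be positive. For each $n$, choose a position that minimizes $\text{error}+\sqrt\kappa$ up to $\delta_n$. Both terms still tend to zero. Since $\sqrt\kappa\gg\kappa$, such an \emph{optimal position} has the following property.
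\begin{itemize}
\item[(O)] If $\kappa\geq\delta_n$, no change of position halves $\kappa$ while raising the error by $O(\kappa)$.
\end{itemize}

\begin{lemma}\label{lem:shrink}
The holes of a degeneration are parabolic. By changing the markings of their blocks, their sizes can be made smaller than any given positive sequence $\delta_n$.
\end{lemma}
\begin{proof}
Take an optimal position among those obtained by pushing. The limit direction $C$ is nilpotent and the block has no cusp. By Lemma \ref{lem:ray}, a fixed push halves the size, so $\kappa<\delta_n$ by (O). The size of a hyperbolic hole is bounded below by a multiple of its translation length, which pushing does not change. So the hole is not hyperbolic.
\end{proof}

\section{Small pairs of pants}\label{sec5}
In this section we show that the small pairs of pants can all be taken abelian.

\subsection{Twisting}
For $a\in\mathrm{SL}(2,\R)$, put
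$$t_a=\tr a,\qquad \Delta_a=t_a^2-4,\qquad X_a=a-\tfrac12t_aI,\qquad \mu(a,b)=\tr(X_aX_b).$$
Then $\tr(ab^{\pm1})=\frac12t_at_b\pm\mu(a,b)$. We lift non-elliptic elements with $t_a\geq2$. For two cuffs of a small pair of pants, $\mu\to0$. If $a$ and $b$ have a common fixed point in $\partial\HH$, then $4\mu(a,b)^2=\Delta_a\Delta_b$. If $m$ is $z\mapsto z+1$, then $\mu(m,a)=a_{21}$.

Let $m$ be a non-trivial element with $t_m\to2$, so that $m=e^{(1+o(1))X_m}$. The traces of $a\,m^kb\,m^{-k}$ are the values, at times spaced by $1+o(1)$, of
$$\tau(s)=\tr\big(a\,e^{sX_m}b\,e^{-sX_m}\big).$$
Put $\nu=\tau-\frac12t_at_b$, $\mu=\mu(m,a)$ and $\mu'=\mu(m,b)$. The derivative $\tau'$ is a triple product in $\mathfrak{sl}(2,\R)$, whose square is a Gram determinant:
\begin{equation}\label{eq:gram}
(\tau')^2=\mu^2\Delta_b+\mu'^2\Delta_a-4\mu\mu'\nu+\Delta_m\big(\nu^2-\tfrac14\Delta_a\Delta_b\big).
\end{equation}
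If $m$ is parabolic, $\tau$ is a polynomial of degree at most $2$, and of degree exactly $2$ when $\mu\mu'\neq0$. If $m$ is hyperbolic, make it diagonal and write $X_a=\left(\begin{smallmatrix}x_a&u_a\\v_a&-x_a\end{smallmatrix}\right)$. Then $u_av_a=\frac14\Delta_a-x_a^2$ and, after rescaling $s$,
\begin{equation}\label{eq:diag}
\nu=2x_ax_b+v_au_be^{s}+u_av_be^{-s}.
\end{equation}
In both cases $\tau$ is constant or unbounded. It is constant only if one of $a,b$ commutes with $m$, or if $a$, $b$ and $m$ have a common fixed point.

\begin{lemma}\label{lem:four}
Let $c_1c_2c_3c_4=1$ be the boundary curves of a four-holed sphere, none of them killed. If the traces of the $c_i$, of $c_1c_2$ and of $c_2c_3$ tend to $2$, then the holonomy is reducible.
\end{lemma}
\begin{proof}
Let $m=c_1c_2$ and suppose that $m\neq1$. For $i=1,2$, let $\tau_i$ and $\nu_i$ correspond to $(a,b)=(c_i,c_3)$. By \eqref{eq:gram}, $\tau_2'=o(1)$ as long as $\nu_2$ is bounded. From $c_1=mc_2^{-1}$ we get
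$$X_{c_1}=\tfrac12\big(t_{c_2}X_m-t_mX_{c_2}-[X_m,X_{c_2}]\big),$$
so $\nu_1=-\nu_2+o(1)$ in the same range. Also $\nu_2(0)=o(1)$. If $\tau_2$ were unbounded, one of $\tau_1,\tau_2$ would go from $2+o(1)$ to $1+o(1)$ in small steps, contradicting (T). So $\tau_2$ is constant.

Hence the holonomy is reducible, or one of $\langle c_1,c_2\rangle$ and $\langle c_3,c_4\rangle$ is abelian. This is also true if $m=1$. By symmetry, the holonomy is reducible or one of $\langle c_2,c_3\rangle$ and $\langle c_4,c_1\rangle$ is abelian. If it is not reducible, then three of the $c_i$ commute, so all four do, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:torus}
If two cuffs of a non-abelian small pair of pants are glued together, the resulting handle is reducible.
\end{lemma}
\begin{proof}
Let $2+\varepsilon$ be the trace of the boundary commutator. Then $\varepsilon\to0$, and $\varepsilon\geq0$ by (T). Suppose that $\varepsilon>0$. Start from the interior cuff. As long as $\Delta_c>2\varepsilon$, replace the current curve $c$ by a non-elliptic non-separating curve of the handle with at most half its translation length, if there is one. This process stops. Let $b$ cross the final curve $c$ once.

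If $c$ is $z\mapsto z\pm1$, then $\varepsilon=b_{21}^2$ and $\tr(bc^k)=t_b\pm kb_{21}$, contradicting (T). So $c$ is hyperbolic, of length $l\to0$. Make it diagonal. Then $p=b_{11}b_{22}=1-\varepsilon/\Delta_c$, and $\tr(bc^k)=b_{11}e^{kl/2}+b_{22}e^{-kl/2}$ varies in steps $o(1)$ while it is bounded. It is not identically zero, for otherwise the handle would preserve the axis of $c$ and the pair of pants would be abelian. By (T) we must have $p\to1$. Then $\Delta_c>2\varepsilon$, and some $bc^k$ has absolute trace between $2\sqrt p$ and $2\cosh(l/4)$. By (T) it is not elliptic, so the process had not stopped.
\end{proof}

Let $c$ be a cusp of a block $Y$. After a bounded change of frame, possibly reversing orientation, we have
\begin{equation}\label{eq:cusp}
X_c=\begin{pmatrix}0&1\\ \Delta_c/4&0\end{pmatrix}.
\end{equation}
We call the interval $|z|<2/\sqrt{\Delta_c}$ of $\R$ the \emph{near side} of $c$. It is the side of the axis on which $Y$ lies, and it is all of $\R$ if $c$ is parabolic.

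\begin{lemma}\label{lem:cusp}
Let $d$ be a hyperbolic curve outside $Y$, joined to $c$ by an arc, with $\Delta_d\to0$ and $\mu=\mu(c,d)\to0$. Suppose that $d$ has a fixed point on the near side. Then $\sqrt{\Delta_d}=o(\mu)$, and twisting along $c$ turns $d$ into a hole of $Y$ of size at most $K|\mu|$, where $K$ depends only on the block. In particular, $c$ and $d$ have no common fixed point.
\end{lemma}
\begin{proof}
The flow of $X_c$ is transitive on the near side, so it moves the fixed point to $0$. Then $X_d=\left(\begin{smallmatrix}x&0\\ \mu&-x\end{smallmatrix}\right)$ with $4x^2=\Delta_d$. The nearest Dehn twist differs from this by a bounded conjugation, so it makes $d$ a hole. Its limit direction is nilpotent by Lemma \ref{lem:hole}, whence $x=o(\mu)$. This is incompatible with $4\mu^2=\Delta_c\Delta_d$.
\end{proof}

\begin{lemma}\label{lem:par}
Let $c$ and $c'$ be parabolic curves, equal or disjoint. Let $a$ and $b$ be disjoint non-elliptic curves of bounded traces that avoid $c$ and $c'$. Suppose that they are joined by an arc that crosses $c$ and then $c'$, once each, and along which $c$ and $c'$ commute. If $0\neq\mu(c,a)\to0$ and $\mu(c',b)\to0$, then $b$ commutes with $c$.
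\end{lemma}
\begin{proof}
Let $m$ be whichever of $c,c'$ has the shorter translation. In \eqref{eq:gram} we then have $0\neq\mu\to0$ and $\mu'\to0$, so the steps are small. Suppose that $b$ does not commute with $m$. If $\mu'=0$, then $\Delta_b>0$ and $\tau$ is affine and non-constant, contradicting (T).

If $\mu'\neq0$, consider the third boundary curve of the pair of pants spanned by $a$ and $c$. It has trace $t_a+o(1)$, so it is not elliptic, and it has the opposite value of $\mu$. Replacing $a$ by this curve if necessary, we may assume $\mu\mu'>0$. By \eqref{eq:gram}, the quadratic polynomial $\nu$ takes all negative values. So $\tau$ crosses $(-2,2)$, contradicting (T).
\end{proof}

We will apply Lemma \ref{lem:par} to holes. If $c$ is a parabolic hole of $Y$, then some member $a$ of a fixed generating set of simple loops of $Y$ does not fix the fixed point of $c$. It has bounded trace, it is non-elliptic by Lemma \ref{lem:hole} and (T), and $0\neq\mu(c,a)=O(\kappa)$.

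\begin{lemma}\label{lem:affine}
A reducible subsurface of genus at least $2$ with parabolic boundary contains arbitrarily short hyperbolic curves.
\end{lemma}
\begin{proof}
The logarithm of the dilation factor at the fixed point is a character of the closed surface obtained by capping off. If its image were cyclic, it would vanish on a handle, contradicting (K). So its image is dense, and it takes arbitrarily small non-zero values on primitive homology classes.
\end{proof}

\subsection{Irreducible pairs of pants}
\begin{lemma}\label{lem:nopar}
In a degeneration, the cuffs of an irreducible small pair of pants $P$ are hyperbolic.
\end{lemma}
\begin{proof}
Suppose that the cuffs are $c,a,a'$, where $c$ is $z\mapsto z\pm1$ and $t_a\geq t_{a'}$. For $\mu=\mu(c,a)$ we have $0<|\mu|=t_a-t_{a'}\leq\Delta_a$. Let $U$ be the union of the abelian pairs of pants that can be reached from $c$, going away from $P$, through abelian pairs of pants. If there are none, let $U$ be an annulus. The cuffs of $U$ are parabolic and its holonomy fixes $\infty$.

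Suppose first that a boundary curve $c'$ of $U$ leads to a piece other than $P$. If that piece is a non-abelian pair of pants, or if $c'$ is a hole, Lemma \ref{lem:par} gives a contradiction. Suppose that $c'$ is a cusp of $Y$. If its translation is bounded, then $\mu(c',a)=O(\Delta_a)$, and Lemma \ref{lem:cusp} gives the absurd estimate $\sqrt{\Delta_a}=o(\Delta_a)$. If it is unbounded, then $c$ is a hole of $Y$ and Lemma \ref{lem:par} applies again.

Suppose next that $\partial U$ consists of $c$ and $a'$. Take a curve $b$ that crosses each of them once. Seen from $U$, the curve $a'$ is a translation by some $t$. Seen from $P$, it is the conjugate of this translation by $b$, so $|\mu|=|t|\,b_{21}^2$. Twisting $b$ along $c$ and along $a'$ gives two arithmetic progressions of traces, with steps $|b_{21}|$ and $|tb_{21}|$. Their product is $|\mu|$, so one of them contradicts (T).

Suppose finally that $\partial U=c$. For a hyperbolic curve $b\subset U$, twisting $ab$ along $c$ gives a progression with step $|\mu|\sqrt{\Delta_b}$. If $U$ has genus at least $2$, Lemma \ref{lem:affine} makes this step small. If $U$ is a handle, let $b$ cross its interior cuff $d$ once. Then $c=[b,d]^{\pm1}$, so $b$ is hyperbolic, and twisting $ab$ along $d$ gives a progression with step $|\mu|/\sqrt{\Delta_b}$. One of the two steps is small, contradicting (T).
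\end{proof}

Consider a small pair of pants with $c=c_1c_2$ hyperbolic and diagonal, of length $l$. We abbreviate $x_{c_i}$ to $x_i$, and so on. Direct computation gives
\begin{equation}\label{eq:x}
x_1=\frac{t_1\cosh(l/2)-t_2}{2\sinh(l/2)},\qquad x_2=\frac{t_2\cosh(l/2)-t_1}{2\sinh(l/2)},\qquad (u_2,v_2)=-(e^{-l/2}u_1,\,e^{l/2}v_1).
\end{equation}
In particular $x_1+x_2=O(l)$. If $c_1$ and $c_2$ are hyperbolic and $c$ is the longest cuff, then $0<x_i=O(l)$. The fixed points of $c_i$ are the roots of $v_iz^2-2x_iz-u_i$. So if in addition the pair of pants is not abelian, then:
\begin{itemize}
\item[(S)] Each side of the axis of the longest cuff contains a fixed point of one of the other two cuffs.
\end{itemize}

\begin{lemma}\label{lem:longest}
In a degeneration, the longest cuff $c$ of an irreducible small pair of pants $P$ is a cusp of a block. One of the other cuffs $d$ satisfies $\sqrt{\Delta_d}=o(\Delta_c)$, and twisting turns it into a hole of that block of size at most $K|\mu(c,d)|$.
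\end{lemma}
\begin{proof}
The cuff $c$ is not a hole, by Lemmas \ref{lem:shrink} and \ref{lem:nopar}. It is not glued to another cuff of $P$, by Lemma \ref{lem:torus}.

Suppose that it is glued to another small pair of pants, with remaining cuffs $c_3,c_4$. Since $x_3+x_4=O(l)$, we can choose $j\in\{3,4\}$ with $x_j\geq-o(1)$. Consider \eqref{eq:diag} for $(a,b)=(c_i,c_j)$, where $i\in\{1,2\}$. We claim that $\nu$ takes a value $o(1)$. If $u_j=v_j=0$, then $x_j=o(1)$ and this is clear. Otherwise, since $u_iv_i\neq0$, we can use \eqref{eq:x} to choose $i$ so that $\nu$ is unbounded below. Then either $\nu$ is onto, or
$$\sup\nu=2x_ix_j-2\sqrt{(x_i^2-\tfrac14\Delta_i)(x_j^2-\tfrac14\Delta_j)}\geq-o(1).$$
The inequality holds because $0<x_i=o(1)$: either both factors under the root are non-negative and the root is at most $|x_ix_j|$, or all terms are $o(1)$. This proves the claim. The steps are small by \eqref{eq:gram}, so some curve that crosses $c$ twice has trace $2+o(1)$. By Lemma \ref{lem:four}, $P$ is reducible, a contradiction.

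So $c$ is a cusp. By (S), Lemma \ref{lem:cusp} applies to one of the other cuffs $d$, and $\mu(c,d)=O(\Delta_c)$.
\end{proof}

\begin{prop}\label{prop:noirr}
There is a degeneration with no irreducible small pair of pants.
\end{prop}
\begin{proof}
Take a degeneration with the least number $N$ of them, and suppose that $N\geq1$. By Lemma \ref{lem:longest}, we can absorb one of them into a block, so that a hyperbolic cuff $d$ becomes a hole. We allow as positions of $d$ all decompositions into the same blocks, rotation pieces and pairs of pants of which at most $N-1$ are irreducible, with $d$ an additional hole of a block that has a cusp. The size $\kappa$ of $d$ is at least a fixed multiple of $\sqrt{\Delta_d}>0$. We can therefore choose an optimal position for a sequence $\delta_n\leq\kappa$, so that (O) applies. By Lemma \ref{lem:hole}, $\sqrt{\Delta_d}=o(\kappa)$.

Fix $\eta>0$. By Lemma \ref{lem:ray}, a fixed push brings $d$ next to a cusp $c'$ of its block, with $|\mu(c',d)|\leq\eta\kappa$. Cut off the pair of pants $P$ bounded by $d$, $c'$ and a new cusp $c$. This gives a degeneration, so $P$ is irreducible by the minimality of $N$, and its cuffs are hyperbolic. Also $|\mu(c,d)|=|\mu(c',d)|+O(\Delta_d)$.

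If $d$ has a fixed point on the near side of $c$, Lemma \ref{lem:cusp} turns it into a hole of size at most $K\eta\kappa+o(\kappa)$.

Otherwise, use the frame \eqref{eq:cusp}, in which the entries $x,u,v$ of $X_d$ tend to $0$. Both fixed points of $d$ have modulus at least $2/\sqrt{\Delta_c}$, so $v=O(u\Delta_c)$ and $x=O(u\sqrt{\Delta_c})$. Hence $\Delta_d=o(\Delta_c)$ and $\mu(c,d)=v+\frac14u\Delta_c=o(\Delta_c)$, and therefore $\Delta_{c'}\sim\Delta_c$. Apply Lemma \ref{lem:longest} to $P$. The short cuff that it provides can only be $d$, which again becomes a hole of size at most $K\eta\kappa+o(\kappa)$, possibly of another block.

These operations leave the other pieces untouched and raise the error by $O(\kappa)$. For small $\eta$ this contradicts (O).
\end{proof}

\subsection{Reducible pairs of pants}
A \emph{region} of a degeneration is a component of the complement of the interiors of the blocks, where a cuff between two blocks is thickened to an annulus.

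\begin{prop}\label{prop:abelian}
There is a degeneration whose small pairs of pants are all abelian.
\end{prop}
\begin{proof}
Among the degenerations given by Proposition \ref{prop:noirr}, take one with as many non-abelian pairs of pants as possible. Suppose that a region $W$ contains one.

If a non-abelian $\langle c_1,c_2\rangle$ is adjacent to an abelian $\langle c_3,c_4\rangle$, their union is reducible. Cutting it along $c_2c_3$ instead gives two non-abelian small pairs of pants, against maximality. So all the pairs of pants of $W$ are non-abelian, and each has a unique fixed point.

These fixed points agree across every cuff. This is clear for a parabolic cuff, and follows from Lemma \ref{lem:torus} for a pair of pants glued to itself. For a hyperbolic cuff between two distinct pairs of pants, \eqref{eq:diag} has at most one exponential term and $x_a,x_b=o(1)$, so Lemma \ref{lem:four} applies. Thus the holonomy of $W$ fixes a point, which we put at $\infty$. Since $\rho$ is not elementary, $W$ has boundary.

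The pair of pants adjacent to a boundary curve has a hyperbolic cuff among its other two. So no boundary curve is a hole, by Lemma \ref{lem:par}, or a parabolic cusp, by Lemma \ref{lem:cusp}. It remains to find a boundary curve $c$ and hyperbolic curves $d\subset W$ with $\Delta_d\to0$ whose finite fixed points lie on both sides of the vertical axis of $c$. One of them will then contradict Lemma \ref{lem:cusp}.

Suppose that $W$ has positive genus. Take any boundary curve $c$ and a non-separating cuff $d$ of $W$. If $d$ is hyperbolic, the boundary of a handle containing it is a translation, non-trivial by (K). Twisting along this boundary moves the fixed point of $d$ arbitrarily far in both directions. If $d$ is parabolic, approaching it from its two sides gives translations of opposite signs. The two band sums with $c$ have the same length as $c$, and their fixed points lie on opposite sides of its axis.

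Suppose that $W$ is planar. Take any of its pairs of pants. Let $m$ be its parabolic cuff if it has one, and its longest cuff otherwise. Let $c$ be a boundary curve of $W$ that is equal to $m$ or lies beyond it. Twisting along $m$ sends the fixed points of the other two cuffs arbitrarily far in both directions, by (S) when $m$ is hyperbolic.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec6}
Fix a degeneration as in Proposition \ref{prop:abelian}.

\subsection{Regions and blocks}
\begin{lemma}\label{lem:regions}
Every region $W$ has boundary and is of one of the following types.
\begin{itemize}
\item[(R)] It is planar, it is bounded by cones, and its holonomy fixes a point of $\HH$.
\item[(H)] Its cuffs are hyperbolic, it is bounded by cusps, and its holonomy preserves a geodesic $L$. It is planar, or it has genus one and a loop crossing a non-separating cuff reverses $L$.
\item[(P)] Its cuffs are parabolic and its holonomy fixes a point of $\partial\HH$. It is planar, or it has genus one and is bounded by cusps.
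\end{itemize}
\end{lemma}
\begin{proof}
Suppose that $W$ is not of type (R). Adjacent abelian pairs of pants lie in the same one-parameter group, so the holonomy of $W$ normalizes that group. In particular $W\neq\Sigma$.

In the hyperbolic case there are no holes, by Lemma \ref{lem:shrink}. The action on the direction of $L$ is a character with values in $\Z/2$ that vanishes on the cuffs. By (K) it vanishes on no handle. This gives (H).

In the parabolic case, suppose that $W$ has positive genus. By (K) it contains a hyperbolic curve $b$. If a boundary curve $c$ is a hole of $Y$, choose $a\subset Y$ with $0\neq\mu(c,a)=O(\kappa)$. Twisting $ab$ along $c$ gives a progression of traces with step $|\mu(c,a)|\sqrt{\Delta_b}$. Lemma \ref{lem:shrink} makes this step small, contradicting (T). So $W$ is bounded by cusps, and its genus is one by Lemmas \ref{lem:affine} and \ref{lem:cusp}.
\end{proof}

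\begin{lemma}\label{lem:blocks}
For large $n$, each block $Y$ carries a $\rho$-equivariant branched immersion with the orientation of $f_Y$, whose area tends to that of $f_Y$, and which has the following form near the boundary.
\begin{enumerate}
\item At a cone, it is a hyperbolic cone of fixed radius, which may be truncated anywhere.
\item At a cusp $c$, it is a piece of $\HH/\langle c\rangle$ that starts at an invariant curve whose length is bounded above and below. It runs to the axis of $c$, or arbitrarily far towards its fixed point, and may be truncated anywhere.
\item At a hole $c$, the boundary is mapped to a horocycle of $c$ that is bounded in the frame of $Y$, and the surface lies on the side of the horoball.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume that $Y$ is positive. Truncate the limit structure along horocycles and small circles, and deform it by the Ehresmann--Thurston principle. At cones and cusps, the invariant curves of $\rho(c)$ converge to those of $\rho_Y(c)$. We can take them as the new boundary and then extend, which gives (1) and (2).

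At a hole, Lemmas \ref{lem:hole} and \ref{lem:shrink} let us choose the frame so that $c$ is $z\mapsto z+t$ with $0<t\to0$. Place the hole at a regular point of $f_Y$, and truncate along a small rectangle with horizontal and vertical sides. After the deformation, we can take the developed boundary to start at a point $p$ of the bottom side, run clockwise around a rectangle, and end at $p+t$. Since $t>0$, this arc and the segment $[p,p+t]$ bound that rectangle. Glue it in. The new boundary is the segment, closed up by $c$, and the surface lies above it.
\end{proof}

\begin{lemma}\label{lem:orient}
All the blocks have the same orientation.
\end{lemma}
\begin{proof}
We first build an equivariant map of area at most $\A(\rho)+o(1)$. On the blocks, use Lemma \ref{lem:blocks}, continuing cones to their vertices and hyperbolic cusps to their axes. Map each region of type (R) to its fixed point, and each region of type (H) into $L$. On a region of type (P), take any equivariant map that sends the boundary to horocycles, and push it towards the fixed point until its area is $o(1)$. Join it to the blocks by annuli between horocycles. These prolong the cusps, and have area $o(1)$ at the holes. We may also ask that the map be constant on a given arc of a region that joins two cones or two cusps.

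It suffices to treat the blocks adjacent to one region $W$. If two of its cones have opposite orientations, Lemma \ref{lem:cancel} applied to two sectors lowers the area by a fixed amount. This contradicts the definition of $\A(\rho)$, and settles type (R).

Suppose that two cusps $c,c'$ of $W$ have opposite orientations and are joined by an arc. In type (H), suppose also that their blocks lie on the same side of $L$, as seen along this arc. If their translations are comparable, their collars contain strips with the same image and with area bounded below, and Lemma \ref{lem:cancel} again gives a contradiction. If the translation of $c'$ is negligible compared to that of $c$, then $c'$ is a hole of the block of $c$. Oriented as a hole, it translates in the same direction as $c$. This is the sign excluded by Lemma \ref{lem:hole}. So there is no such pair of cusps.

In type (H) with genus one, any two cusps are on the same side along a suitable arc, so we are done. In planar type (H), if both orientations occurred, they would occupy opposite sides of $L$. All the boundary translations would then have the same sign, although their sum is zero.

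In type (P), all cusps have the same orientation, and there is at most one hole by Lemma \ref{lem:par}. If there is a hole, then $W$ is planar. Its boundary translations add up to zero, so the hole and the cusps translate in opposite directions. By Lemma \ref{lem:hole}, they have the same orientation.
\end{proof}

\subsection{Gluing}
\begin{proof}[Proof of Proposition \ref{prop:tame}]
After a reflection, all the blocks are positive. We extend the maps of Lemma \ref{lem:blocks} over each region $W$, for large $n$. In type (R) this is Lemma \ref{lem:rot}.

In type (H), let the height be the signed distance to $L$, and truncate the cusps at heights $\pm1$. Since the blocks are positive, a boundary curve of $W$ translates positively exactly when its block lies below $L$. If $W$ is planar, Lemma \ref{lem:trans} applies. If it has genus one, cut it along a non-separating cuff. The two new boundary curves translate in the same direction, so Lemma \ref{lem:trans} lets us put both at height $0$. They are then glued by the holonomy of a crossing loop, which preserves $L$ and exchanges its sides.

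In type (P), put the fixed point at $\infty$. As boundary curves of $W$, the cusps translate positively and a hole translates negatively. By Lemma \ref{lem:shrink}, we may assume that the hole lies higher than all the cusps. If $W$ is planar, Lemma \ref{lem:trans} applies. If it has genus one, it has only cusps, and we cut it along a non-separating cuff. The new boundary curves translate by some $t>0$ and $-t'<0$, and $t'>t$ because the sum of all the translations is zero. In the upper half-plane, put them at heights $Tt$ and $Tt'$, with $T$ large. Lemma \ref{lem:trans} applies, and the two horocycles are glued by the holonomy of a crossing loop, which dilates by $t'/t$.

So $\rho$ is geometric, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We saw that a pinch is not geometric. Conversely, let $\eu(\rho)>0$. By Proposition \ref{prop:wild}, we may assume that $\rho$ is tame. By Proposition \ref{prop:tame} and Lemma \ref{lem:sum}(1), it is the connected sum of a positive representation $\rho_0$ and of elementary representations.

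No elementary summand is both reducible and non-abelian. Indeed, such a summand, fixing $\infty$, has a hyperbolic curve $b$, and its image contains a dense group of translations $u_s$. Take a curve $a$ of the summand $\rho_0$ that does not fix $\infty$. Moving the tube produces the curves $a\,u_sb\,u_s^{-1}$. Their traces are a non-constant affine function of $s$, contradicting (T).

A summand that preserves a geodesic has a system of handles all but one of which preserve its direction. Those handles are abelian, and by the surface relation so is the last one. Thus every elementary summand is a connected sum of tori. The holonomy of each torus lies in a one-parameter group. If it is cyclic, it is $(1,t)$ in a suitable basis. Otherwise, by tameness, it is dense in a non-compact one-parameter group, and its $\mathrm{SL}(2,\Z)$-orbit accumulates on $(1,t)$ for every $t$ in that group. In that case we choose $t$ outside the image of $\rho_0$.

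So the orbit closure of $\rho$ contains $\rho'=\rho_0\#(1,t_1)\#\cdots\#(1,t_r)$. Suppose that $r=0$, or that $\rho_0$ is not Fuchsian, or that some $t_i$ lies outside its image. We apply Lemma \ref{lem:sum}(3) repeatedly, starting with that $t_i$ in the last case; the sum is not Fuchsian after the first step. Then $\rho'$ is geometric, and so is $\rho$ by openness. In the remaining case all the tori were cyclic, so $\rho'$ lies in the orbit of $\rho$, and it is a pinch by Lemma \ref{lem:sum}(3).
\end{proof}

\section{Domination and anti-de Sitter manifolds}\label{sec7}
We use the following form of the Schwarz lemma. For two conformal hyperbolic cone metrics on a closed Riemann surface, if the angles of the second are at most those of the first, and are smaller somewhere, then the second metric is strictly larger away from the cone points. For branched metrics this is the case $\phi=0$ of \cite[Proposition 3.2]{DMS}.

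\begin{proof}[Proof of Theorem \ref{thmB}]
Under (2), the area of $f$ is strictly less than that of $h$, which is $2\pi|k|$. The area of $f$ is at least $2\pi|\eu(\rho)|$, and $|k|\leq2g-2$. So (1) holds.

Assume (1). Composing $f$ or $h$ with a reflection does not change its pullback metric, so we may assume that $e=\eu(\rho)$ and $k$ are positive.

Suppose that $\rho$ is not a pinch. By Theorem \ref{thmA}, there is a complex structure with a holomorphic $\rho$-equivariant map $f$. Its branching divisor $D$ has degree $2g-2-e$. As in \cite[Theorem A]{DMS}, choose an effective divisor $D'\leq D$ of degree $2g-2-k$, and let $h$ be the developing map of the conformal hyperbolic metric branched along $D'$. Its holonomy has Euler number $k$, and $f^*\sigma<h^*\sigma$. Both maps are holomorphic, hence harmonic.

Suppose that $\rho$ is a pinch onto a hyperbolic surface $\Sigma_0$ of genus $g_0$, so that $e=2g_0-2$. Let $\sigma_1$ be the conformal hyperbolic metric on $\Sigma_0$ with one cone point $p$, of angle $\pi$. Its area is $2\pi e+\pi$. The identity $(\Sigma_0,\sigma_1)\to\Sigma_0$ is strictly contracting, and its dilation tends to $0$ at $p$. Precompose it with a smooth radial map that is $3$-Lipschitz, collapses a small disc about $p$, and is the identity outside the disc of twice the radius. For a small enough disc, the result is still strictly contracting.

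Take a hyperbolic surface of genus $g-g_0$ with one cone point of angle $\pi$ and $2(g-g_0)-2$ simple branch points. Its area is $\pi$. Glue it to $(\Sigma_0,\sigma_1)$ inside the collapsed disc, by Lemma \ref{lem:rot}. We obtain a branched hyperbolic metric on $\Sigma$ of area $2\pi(e+1)$. Extend our map by a constant over the new part. Its lift $f$ is $\rho$-equivariant, is constant near the branch points, and is dominated by this metric. This proves (2) for $k=e+1$. For larger $k$, remove branch points as in the previous case, which only increases the metric.
\end{proof}

Corollary \ref{corC} follows by applying \cite[Theorem B]{DMS} to the maps $f$ and $h$.

\end{document}
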